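\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ca}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ci}{\mathcal I}
\newcommand{\ck}{\mathcal K}
\newcommand{\cp}{\mathcal P}
\newcommand{\cz}{\mathcal Z}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\Sph}{\mathbb S}
\newcommand{\su}{\mathsf{su}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\et}{\textup{\'et}}
\let\le\leqslant
\let\ge\geqslant
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
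\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Invertible $A_\infty$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invertible presentable stable $\infty$-category over a
connective commutative ring spectrum is compactly generated. Thus an
invertible H-unital $A_\infty$-category is Morita equivalent to a unital
Azumaya algebra, and the category of spectra is the only invertible
presentable stable $\infty$-category over the sphere.
\end{abstract}

\maketitle

\section{Introduction}

Many $A_\infty$-categories met in geometry and in localization theory come
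without identity morphisms. Whether identities can be supplied is a basic
question, since representable modules, compact generators, and the
description of categories by algebras all depend on them.

For a fixed $A_\infty$-category the question is well understood. Lyubashenko
and Manzyuk \cite{LM} showed that the notions of unit due to Lyubashenko, to
Kontsevich and Soibelman, and to Fukaya agree, so that having units is a
property that can be tested up to homotopy. Lurie \cite[\S5.4.3]{HA} proved a
statement of the same kind that applies to ring spectra. The question changes
if the $A_\infty$-category may be replaced by a Morita equivalent one. The
natural class to consider is then that of H-unital $A_\infty$-categories,
which goes back to Wodzicki \cite{Wod} and Lef\`evre-Hasegawa \cite{LH}. Their
derived categories are dualizable presentable stable $\infty$-categories, and
units can be supplied precisely when the derived category is compactly
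generated. An example of Keller \cite{Kel} shows that compact generation can
fail, and a recent example of Frolov \cite{Fro} shows that it can fail for a
smooth category.

A stronger condition than smoothness is invertibility with respect to the
tensor product. Compactly generated invertible categories are the module
categories of Azumaya algebras. They were classified by To\"en \cite{Toe} over
simplicial commutative rings and by Antieau and Gepner \cite{AG} over
connective commutative ring spectra. To\"en also introduced the a priori
bigger group of all invertible categories \cite[\S2]{Toe}, and raised the
problem of describing it (see the introduction of \cite{Ste}). Stefanich
\cite{Ste} proved that the two groups agree when the ground ring has only
finitely many non-zero homotopy groups; he reports that Antieau and Ramzi
found the Noetherian case independently. This leaves out the sphere spectrum,
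as well as $ku$, $MU$, and general simplicial commutative rings.

We solve the problem over every connective commutative ring spectrum $R$: all
invertible $R$-linear presentable stable $\infty$-categories are compactly
generated (Theorem~\ref{thm-main}). The main ingredient is an algebraization
theorem for an arbitrary smooth and proper category $\cc$, not assumed to have
any compact objects (Theorem~\ref{thm-algebraization}). It says that a
compatible family of compact objects over the truncations $\tau_{\le n}R$
comes from a unique compact object of $\cc$. The difficulty is that unbounded
modules are not determined by their reductions to the rings $\tau_{\le n}R$,
while $\cc$ has neither a $t$-structure nor a generator with which to bound
them. We show that smoothness makes a certain ideal of morphisms finitely
generated. Each generator of the ideal is a product of two elements of the
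ideal, and this leads to a connectivity estimate that is uniform in $n$. The
theorem of Stefanich is used as an input. The argument needs $R$ to be
connective, and we make no claim about non-connective ground rings.

\section{Preliminaries}

We use the language of \cite{HA} and say `category' for `$\infty$-category'.
Degrees are homological, tensor products are derived, and morphisms are
composed from right to left.

Throughout, $R$ is a connective $E_\infty$-ring and $R_n=\tau_{\le n}R$.
Unadorned tensor products are taken over $R$. An \emph{$R$-category} is a
presentable stable category tensored over $\Mod_R$. A \emph{continuous}
functor is an $R$-linear functor that preserves colimits. For an $R$-category
$\cc$, we denote by $\Hom(x,y)$ the $R$-module of morphisms, by $\cc^c$ the
subcategory of compact objects, by $\End\cc$ the category of continuous
endofunctors, and by $\cc^\vee$ the category of continuous functors
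$\cc\to\Mod_R$. For an $E_\infty$-algebra $R'$ over $R$, we put
$\cc_{R'}=\cc\otimes\Mod_{R'}$.

Let $W$ be a bounded below $R$-module, for instance a perfect one. Then $W$ is
\emph{complete}, that is, $W\simeq\lim_nW\otimes R_n$. Moreover,
\begin{equation}\label{eq-nakayama}
V\otimes R_0=0\quad\Longrightarrow\quad\Hom(V,W)=0
\end{equation}
for every $R$-module $V$, since $W$ is the limit of its Postnikov tower, whose
layers are $R_0$-modules. In particular, $W\otimes R_0=0$ implies $W=0$.

Let $\phi$ be a morphism of modules over a connective $E_\infty$-ring $R'$.
For $d\in\ZZ$, we write $\dep\phi\le d$ if $\phi$ factors through a
$(-d)$-connective $R'$-module. If this holds for some $d$, then $\phi$ has
\emph{finite depth}. The condition $\dep\phi\le d$ is preserved by composition
with arbitrary morphisms, by arbitrary direct products, and by restriction of
scalars. It implies that $\dep(\phi\otimes_{R'}K)\le d-c$ for each
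$c$-connective module $K$. If it holds for all $d\in\ZZ$, then $\phi$ vanishes
on homotopy groups. We need the following form of the ghost lemma.

\begin{lemma}\label{lem-two-step}
Let $F'\to F\to F''$ be a fiber sequence of functors with values in
$\Mod_{R'}$, and let $f:x_0\to x_1$ and $g:x_1\to x_2$ be morphisms of their
source. If $\dep F''(f)\le d$ and $\dep F'(g)\le d$, then $\dep F(gf)\le d$.
\end{lemma}

\begin{proof}
Let $F''(f)$ factor through $K''$ and let $F'(g)$ factor through $K'$, where
$K'$ and $K''$ are $(-d)$-connective. Then $F(f)$ factors through
$B=F(x_1)\times_{F''(x_1)}K''$, which is an extension of $K''$ by $F'(x_1)$.
The restriction of the composite $B\to F(x_1)\to F(x_2)$ to $F'(x_1)$ factors
through $K'$. Hence this composite factors through the pushout
$B\sqcup_{F'(x_1)}K'$. The latter is an extension of $K''$ by $K'$, so it is
$(-d)$-connective.
\end{proof}

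We also use Verdier quotients. Recall that a morphism vanishes in a Verdier
quotient if and only if it factors through an object of the subcategory being
factored out. To keep such quotients small, we tacitly bound the cardinalities
of the homotopy groups of all modules involved.

\section{Definitions}

An \emph{$R$-quiver} with a set of objects $S$ is a family of $R$-modules
$\ca(X,Y)$, $X,Y\in S$. Such quivers form a monoidal category, with
$(\ca\otimes\ca')(X,Z)=\bigoplus_Y\ca(X,Y)\otimes\ca'(Y,Z)$. Its unit object
is the discrete quiver $RS$.

\begin{definition}[cf.\ \cite{LM}, {\cite[\S5.4.3]{HA}}]
An \emph{$A_\infty$-category} over $R$ is a non-unital associative algebra
$\ca$ in the category of $R$-quivers with a given set of objects $S$. It is
\emph{unital} if it underlies a unital algebra.
\end{definition}

Adjoining units to $\ca$ gives a unital $A_\infty$-category
$\ca^\su=RS\oplus\ca$ with an augmentation $\ca^\su\to RS$.

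\begin{definition}[Wodzicki \cite{Wod}, Lef\`evre-Hasegawa \cite{LH}]
The \emph{derived category} $D(\ca)$ is the kernel of the extension of scalars
$\Mod_{\ca^\su}\to\Mod_{RS}$. The $A_\infty$-category $\ca$ is
\emph{H-unital} if $RS\otimes_{\ca^\su}RS\to RS$ is an equivalence. Two
$A_\infty$-categories are \emph{Morita equivalent} if their derived categories
are equivalent as $R$-categories.
\end{definition}

\begin{proposition}\label{prop-units}
The derived category of an H-unital $A_\infty$-category $\ca$ is a dualizable
$R$-category. It is compactly generated if and only if $\ca$ is Morita
equivalent to a unital $A_\infty$-category.
\end{proposition}

\begin{proof}
H-unitality says that the continuous functor $\Mod_{RS}\to\Mod_{\ca^\su}$ is
fully faithful. Hence the inclusion of $D(\ca)$ into $\Mod_{\ca^\su}$ has a
continuous right adjoint. Thus $D(\ca)$ is a retract of a compactly generated
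category, and so is dualizable. If $\ca'$ is unital with a set of objects
$S'$, then $(\ca')^\su\simeq RS'\times\ca'$. Therefore $D(\ca')$ is the usual
category of $\ca'$-modules, which is compactly generated by the representable
ones. Conversely, a compactly generated $R$-category is the category of
modules over its full subcategory on a set of compact generators \cite{SS}.
\end{proof}

For a dualizable $R$-category $\cc$, we have
$\End\cc\simeq\cc^\vee\otimes\cc$. The evaluation functor thus becomes a trace
$\tr_\cc:\End\cc\to\Mod_R$.

\begin{definition}[cf.\ \cite{Toe,AG,Ste}]
A dualizable $R$-category $\cc$ is \emph{smooth} if $\Id_\cc$ is a compact
object of $\End\cc$. It is \emph{proper} if the right adjoint of $\tr_\cc$ is
continuous. An $R$-category $\cc$ is \emph{invertible} if
$\cc\otimes\cc'\simeq\Mod_R$ for some $R$-category $\cc'$, and \emph{trivial}
if $\cc\simeq\Mod_R$. An H-unital $A_\infty$-category is \emph{invertible} if
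its derived category is.
\end{definition}

All these conditions are preserved by extension of scalars. An invertible
category is dualizable, and its evaluation and coevaluation functors are
equivalences. It is therefore smooth and proper, and
$\End\cc\simeq\Mod_R$.

The following theorem collects the known results on invertible categories that
we use. Here $\Pic(R)$ is the group of invertible $R$-modules, and $\Br(R)$ is
the group of compactly generated invertible $R$-categories.

\begin{theorem}\label{thm-known}
Let $R$ be a connective $E_\infty$-ring.
\begin{itemize}
\item[(a)] \textup{(To\"en \cite{Toe}, Antieau--Gepner
\cite[\S\S3, 5, 7]{AG}.)} Each compactly generated invertible $R$-category is
equivalent to $\Mod_A$ for an Azumaya $R$-algebra $A$, and becomes trivial
over a faithfully flat \'etale $R$-algebra. The maps $\Pic(R)\to\Pic(R_0)$ and
$\Br(R)\to\Br(R_0)$ are bijective, and
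\[
\Br(R)\cong H^1_\et(\Spec R_0,\ZZ)\times H^2_\et(\Spec R_0,\GG_m).
\]
\item[(b)] \textup{(To\"en \cite{Toe}, Lurie \cite[\S6]{DAG}.)} Let $R\to R'$
be faithfully flat and \'etale, and let $\cc$ be an $R$-category. If
$\cc_{R'}$ is compactly generated, then so is $\cc$.
\item[(c)] \textup{(Stefanich \cite[\S5.6]{Ste}.)} If $R=R_n$ for some $n$,
then every invertible $R$-category is compactly generated.
\end{itemize}
\end{theorem}

Our goal is to remove the hypothesis in (c). This is done in
Section~\ref{sec-tower}, after a study of smooth and proper categories.

\section{Small morphisms}

Let $\cc$ be a dualizable $R$-category. We realize it as a full subcategory of
a compactly generated $R$-category $\cd$, in such a way that the inclusion $i$
is continuous and has a continuous right adjoint $i^R$. For instance, one can
take $\cd=\Ind(\cc^{\omega_1})$, see \cite[\S1]{Efi} and \cite[\S1]{Ram}. Put
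$\Gamma=ii^R$ and $\Lambda=\cofib(\Gamma\to\Id_\cd)$. Then $\cc=\ker\Lambda$,
$\Gamma\Lambda=0$, and $\Hom(z,M)=0$ whenever $z\in\cc$ and $\Gamma M=0$. The
compact objects of $\cc$ are the objects of $\cc$ that are compact in $\cd$.

Put $\cp=\cd^c$. An object $M\in\cd$ is identified with the exact $R$-linear
functor $a\mapsto M(a)=\Hom(a,M)$ on $\cp^\op$. An exact $R$-linear functor on
$\cp$ is identified with its continuous extension to $\cd$. For $b\in\cp$, we
write $b^\vee=\Hom(b,-)\in\cd^\vee$. For $y\in\cd^\vee$ and $z\in\cd$, we
denote by $y\boxtimes z$ the endofunctor $x\mapsto y(x)\otimes z$. The objects
$b^\vee\boxtimes a$, where $a,b\in\cp$, are compact generators of $\End\cd$,
and $\tr_\cd(b^\vee\boxtimes a)=\Hom(b,a)$.

The functor
\[
j:\End\cc\to\End\cd,\qquad\Phi\mapsto i\Phi i^R,
\]
has the continuous right adjoint $\Psi\mapsto i^R\Psi i$, and
$\tr_\cd j\simeq\tr_\cc$. In particular, if $\cc$ is smooth, then
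$\Gamma=j(\Id_\cc)$ is compact in $\End\cd$.

\begin{definition}[cf.\ Krause \cite{Kra}, Efimov \cite{Efi}]
A morphism of $\cp$ is \emph{small} if it factors through an object of $\cc$.
An exact $R$-linear functor $F$ from $\cp$ or $\cp^\op$ to a category of
modules is \emph{negligible} if $F(f)$ vanishes on homotopy groups for each
small $f$. It is \emph{almost bounded below} if $F(f)$ has finite depth for
each small $f$.
\end{definition}

Small morphisms form the ideal that Krause attaches to a smashing subcategory.
They play the role of the compact morphisms of $\cc$. The next two lemmas are
standard in that theory, and we prove them in the form needed here.

\begin{lemma}\label{lem-small}
Let $a,b,b_1\in\cp$.
\begin{itemize}
\item[(a)] Each morphism $a\to z$ with $z\in\cc$ factors through a small
morphism $a\to a'$. Each small morphism is a composite of two small morphisms.
\item[(b)] Each morphism $b_1^\vee\to b^\vee\Gamma$ factors through
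$v^\vee:b_1^\vee\to b_2^\vee$ for some small $v:b_2\to b_1$.
\item[(c)] A negligible functor on $\cp$ vanishes on $\cc$. An object
$M\in\cd$ is negligible if and only if $\Gamma M=0$, and then $M(f)$ is null
for each small $f$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $z$ as a filtered colimit of objects $a_k\in\cp$, and lift $a\to z$
to some $a_k$. Since $\colim\Lambda a_k=\Lambda z=0$, after increasing $k$ the
composite $a\to a_k\to\Lambda a_k$ is null. Then $a\to a_k$ lifts to
$\Gamma a_k$, so it is small. For the second claim, apply the first to a
factorization $a\to z\to a''$ of the given small morphism.

(b) By the Yoneda lemma, we are given a morphism $b\to\Gamma b_1$. Write
$\Gamma b_1=\colim a_k$ with $a_k\in\cp$. The composites
$v_k:a_k\to\Gamma b_1\to b_1$ are small, and the morphisms $\Gamma v_k$
exhibit $\Gamma b_1$ as $\colim\Gamma a_k$. Hence $b\to\Gamma b_1$ factors
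through some $\Gamma v_k$, which is the claim.

(c) The first assertion follows from (a). If $\Gamma M=0$, then
$\Hom(z,M)=0$ for $z\in\cc$, so $M(f)$ is null for small $f$. Conversely, let
$M$ be negligible, and let $p:a\to\Gamma M$ be any morphism with $a\in\cp$. By
(a), $p=p'f_2f_1$ with $f_1$ and $f_2$ small. The composite of $p'f_2$ with
$\Gamma M\to M$ is null, so $p'f_2$ lifts to $\Lambda M[-1]$. As
$\Gamma\Lambda M=0$, the composite of this lift with $f_1$ is null. Thus
$p=0$, and $\Gamma M=0$.
\end{proof}

By Lemmas~\ref{lem-two-step} and \ref{lem-small}(a), almost bounded below
functors are closed under fibers and cofibers.

\begin{lemma}\label{lem-proper}
Let $\cc$ be proper, and let $f:a\to a'$ and $g:b\to b'$ be small. Then the
map $\Hom(f,g):\Hom(a',b)\to\Hom(a,b')$ factors through a perfect $R$-module.
\end{lemma}

\begin{proof}
This map is the trace of
$f^\vee\boxtimes g:a'^\vee\boxtimes b\to a^\vee\boxtimes b'$. Since $f$ lifts
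to $\Gamma a'$ and $g$ lifts to $\Gamma b'$, the morphism $f^\vee\boxtimes g$
factors through
\[
(a^\vee\Gamma)\boxtimes\Gamma b'=\Gamma(a^\vee\boxtimes b')\Gamma.
\]
This object has the form $j(\Phi)$. Let $\rho$ be the right adjoint of
$\tr_\cc$, and write $\tr_\cc\Phi$ as a filtered colimit of perfect modules
$P_k$. The functors $j$ and $\rho$ are continuous, and $a'^\vee\boxtimes b$ is
compact. Hence the composite
\[
a'^\vee\boxtimes b\to j(\Phi)\to j\rho(\tr_\cc\Phi)
\]
factors through some $j\rho(P_k)$. Applying $\tr_\cd$ and the counit of the
adjunction, we see that $\Hom(a',b)\to\tr_\cc\Phi$ factors through $P_k$.
\end{proof}

We now turn to smoothness. A class of morphisms of $(\End\cd)^c$ is called an
\emph{annihilator} if it consists of all morphisms that are taken to zero by
each member of some collection of exact functors defined on $(\End\cd)^c$.

\begin{lemma}\label{lem-smooth}
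Let $\cc$ be smooth, and let $\ci$ be a directed union of annihilators. If
$\ci$ contains $v^\vee\boxtimes u$ for all small $u$ and $v$, then it contains
$\id_\Gamma$.
\end{lemma}

\begin{proof}
Let $\ck$ be the class of all $\Phi\in\End\cd$ such that each morphism
$\Theta\to\Phi$ from a compact object factors through a morphism
$\Theta\to\Theta_1$ belonging to $\ci$. Clearly, $\ck$ contains $0$ and is
closed under shifts and filtered colimits.

Let $\Phi'\to\Phi\to\Phi''$ be a fiber sequence with $\Phi',\Phi''\in\ck$, and
let $\Theta\to\Phi$ be given. Factor $\Theta\to\Phi''$ through a morphism
$\theta'':\Theta\to\Theta''$ in $\ci$, and put $\Theta'=\fib\theta''$. Factor
the induced morphism $\Theta'\to\Phi'$ through a morphism
$\theta':\Theta'\to\Theta_1'$ in $\ci$. Then $\Theta\to\Phi$ factors through
\[
\theta:\Theta\to\Theta\sqcup_{\Theta'}\Theta_1'.
\]
Suppose that an exact functor $T$ annihilates $\theta'$ and $\theta''$. Then
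$T\Theta'\to T\Theta$ has a section, and its composite with $T\theta$ is null.
Hence $T\theta=0$. As $\theta'$ and $\theta''$ lie in a common annihilator
contained in $\ci$, we get $\theta\in\ci$. Thus $\ck$ is closed under
extensions, and therefore under all colimits.

Let $a,b\in\cp$. Each morphism from a compact object to
$(b^\vee\Gamma)\boxtimes\Gamma a$ factors through some
$b_1^\vee\boxtimes a_1$, by means of morphisms $b_1^\vee\to b^\vee\Gamma$ and
$a_1\to\Gamma a$. By Lemma~\ref{lem-small}(a,b), it then factors through
$v^\vee\boxtimes u$ for some small $u$ and $v$. Thus
$\Gamma(b^\vee\boxtimes a)\Gamma\in\ck$. It follows that
$\Gamma\Phi\Gamma\in\ck$ for all $\Phi\in\End\cd$. In particular,
$\Gamma\in\ck$. Since $\Gamma$ is compact, $\id_\Gamma$ factors through a
morphism of $\ci$, and so belongs to $\ci$.
\end{proof}

The first consequence is that the ideal of small morphisms is finitely
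generated, in the following sense.

\begin{proposition}\label{prop-finite}
Let $\cc$ be smooth. There is a finite set $\fu$ of small morphisms with the
following property. Let $H$ be an exact $R$-linear functor from $\cp$ or
$\cp^\op$ to a small $R$-linear stable category $\cz$. If $H$ annihilates the
elements of $\fu$, then it annihilates all small morphisms.
\end{proposition}

\begin{proof}
Replacing $\cz$ by its opposite, we may consider covariant functors only. Such
a functor extends to a continuous functor $H:\cd\to\Ind\cz$. Composition with
it is an exact functor $\Theta\mapsto H\Theta$ on $(\End\cd)^c$. For a finite
set $\fu$ of small morphisms, let $\ci_\fu$ be the class of those $\theta$ for
which $H\theta=0$ whenever $H$ annihilates $\fu$. These classes form a
directed family of annihilators. We have $v^\vee\boxtimes u\in\ci_{\{u\}}$,
because $H\circ(v^\vee\boxtimes u)=v^\vee\boxtimes H(u)$ by $R$-linearity.

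By Lemma~\ref{lem-smooth}, $\id_\Gamma\in\ci_\fu$ for some $\fu$. If $H$
annihilates this set, then $H\Gamma=0$. A small morphism $a\to a'$ factors
through $\Gamma a'$, so $H$ annihilates it.
\end{proof}

\begin{lemma}\label{lem-pairing}
Let $\cc$ be smooth. If $N:\cp\to\Mod_R$ and $G\in\cc$ are almost bounded
below, then the module $N(G)$ is bounded below.
\end{lemma}

\begin{proof}
Consider the exact functor $\Theta\mapsto N(\Theta G)$ from $(\End\cd)^c$ to
the Verdier quotient of $\Mod_R$ by the bounded below modules. It takes
$v^\vee\boxtimes u$ to $G(v)\otimes N(u)$, which has finite depth if $u$ and
$v$ are small. By Lemma~\ref{lem-smooth}, it annihilates $\id_\Gamma$. Hence
$N(G)=N(\Gamma G)$ is a retract of a bounded below module.
\end{proof}

\section{The Postnikov tower of the ground ring}\label{sec-tower}

We keep the notation of the previous section. A \emph{tower} is a sequence of
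exact $R$-linear functors $F_n$, $n\ge0$, defined either all on $\cp$ or all
on $\cp^\op$, with values in $\Mod_{R_n}$, together with equivalences
$F_{n+1}\otimes_{R_{n+1}}R_n\simeq F_n$. The depth of $F_n(f)$ is measured
over $R_n$. The following estimate is the central step of the paper.

\begin{proposition}\label{prop-uniform}
Let $\cc$ be smooth, and let $(F_n)$ be a tower of almost bounded below
functors. For each small $f$, there is an integer $d$ such that
$\dep F_n(f)\le d$ for all $n$.
\end{proposition}

\begin{proof}
Take $\fu$ as in Proposition~\ref{prop-finite}. Let $\delta_n$ be the least
non-negative integer such that $\dep F_n(u)\le\delta_n$ for all $u\in\fu$. Let
$\cz$ be the Verdier quotient of $\prod_n\Mod_{R_n}$ by the subcategory of
sequences that are bounded below uniformly in $n$. This subcategory is stable
under tensoring with perfect $R$-modules, so $\cz$ is $R$-linear. The functor
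\[
a\longmapsto\bigl(F_n(a)[\delta_n]\bigr)_{n\ge0}\in\cz
\]
annihilates $\fu$, hence all small morphisms. In other words, for each small
$f$ there is an integer $c(f)\ge0$ such that
\begin{equation}\label{eq-comparison}
\dep F_n(f)\le\delta_n+c(f)\qquad\text{for all }n.
\end{equation}
It remains to show that the sequence $(\delta_n)$ is bounded.

Write each $u\in\fu$ as a composite of two small morphisms. Let $c$ be the
largest of the numbers $c(f)$, where $f$ runs over the finitely many factors
so obtained. Fix $n\ge0$ and put $k=n+c+1$. The $R_k$-module
$J=\tau_{>c}R_k$ has its homotopy groups in degrees from $c+1$ to $k$. The
fiber of $J\to J\otimes_{R_k}R_n$ is $J\otimes_{R_k}\tau_{>n}R_k$, which is
$(k+1)$-connective. Therefore $J\simeq\tau_{\le k}(J\otimes_{R_k}R_n)$ is the
restriction of a $(c+1)$-connective $R_n$-module, which we also denote by $J$.
Tensoring the fiber sequence $J\to R_k\to R_c$ with $F_k$, we obtain a fiber
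sequence
\[
F_n\otimes_{R_n}J\longrightarrow F_k\longrightarrow F_c
\]
of functors with values in $\Mod_{R_k}$.

Let $f$ be one of the chosen factors. By \eqref{eq-comparison},
\[
\dep F_c(f)\le\delta_c+c,\qquad
\dep\bigl(F_n(f)\otimes_{R_n}J\bigr)\le\delta_n+c-(c+1)<\delta_n.
\]
Applying Lemma~\ref{lem-two-step} to the two factors of each $u\in\fu$, we get
\[
\delta_{n+c+1}\le\max(\delta_c+c,\ \delta_n).
\]
By induction, $\delta_n\le\max(\delta_0,\dots,\delta_c)+c$ for all $n$.
\end{proof}

\begin{proposition}\label{prop-limit}
Under the assumptions of Proposition~\ref{prop-uniform}, the functor
$F=\lim_nF_n$ with values in $\Mod_R$ is almost bounded below. For each $n$,
the fiber of the canonical morphism $F\otimes R_n\to F_n$ is negligible.
\end{proposition}

\begin{proof}
Write a given small morphism as $f=g''g'$, where each of $g'$ and $g''$ is a
composite of two small morphisms. By Proposition~\ref{prop-uniform}, there is
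a number $d$ that bounds the depth of $F_k$ on these four morphisms, for all
$k$. In what follows, $g$ stands for either $g'$ or $g''$.

The functor $F$ is the fiber of an endomorphism of $\prod_kF_k$. By
Lemma~\ref{lem-two-step}, $\dep F(g)\le d+1$. Thus $F$ is almost bounded
below. Similarly, for $m\ge0$ the functor
\[
F^{>m}=\fib(F\to F_m)\simeq\lim_{k\ge m}F_k\otimes_{R_k}\tau_{>m}R_k
\]
is the fiber of an endomorphism of
$\prod_{k\ge m}F_k\otimes_{R_k}\tau_{>m}R_k$. As the modules $\tau_{>m}R_k$
are $(m+1)$-connective, we get $\dep F^{>m}(g)\le d-m$.

Fix $n$, and let $E$ be the fiber of $F\otimes R_n\to F_n$. For each $m\ge n$,
this morphism factors as
\[
F\otimes R_n\longrightarrow F_m\otimes R_n\longrightarrow
F_m\otimes_{R_m}R_n\simeq F_n.
\]
Hence there is a fiber sequence
\[
F^{>m}\otimes R_n\longrightarrow E\longrightarrow F_m\otimes_{R_m}K_m,
\qquad K_m=\fib(R_m\otimes R_n\to R_n).
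\]
As an $R$-module, $K_m$ is the cofiber of the section
$R_n\to R_m\otimes R_n$. This cofiber is $(\tau_{>m}R)[1]\otimes R_n$, so
$K_m$ is $(m+2)$-connective. Thus both outer terms of the fiber sequence take
$g$ to a morphism of depth at most $d-m$. By Lemma~\ref{lem-two-step},
$\dep E(f)\le d-m$. Since $m$ is arbitrary, $E(f)$ vanishes on homotopy
groups.
\end{proof}

For $a\in\cp$, put $\hat a=\lim_na\otimes R_n\in\cd$. The next lemma allows us
to remove this completion.

\begin{lemma}\label{lem-completion}
Let $\cc$ be proper, let $G\in\cc$, and let $f:a\to a'$ be small. For each
morphism $s:G\to\hat a$, the composite $\hat fs:G\to\hat a'$ lifts to $a'$.
\end{lemma}

\begin{proof}
Consider the exact functor $L:\cp\to\cd$, $L(a)=\cofib(a\to\hat a)$, and
extend it to $\cd$ by filtered colimits. For $b\in\cp$, the module
$\Hom(b,La)$ is the cofiber of the map from $\Hom(b,a)$ to its completion.
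Perfect modules are complete. Hence, by Lemma~\ref{lem-proper}, the map
$\Hom(g,Lh)$ is null for all small $g$ and $h$.

Let $z\in\cc$. Each element of $\pi_*\Hom(b,Lz)$ comes from a morphism
$a_1\to z$ with $a_1\in\cp$, which factors through a small morphism
$h:a_1\to a_2$. It follows that $Lz$ is negligible. By
Lemma~\ref{lem-small}(c), $\Hom(G,Lz)=0$. Now $f$ factors through some
$z\in\cc$, so the composite $G\to\hat a\to La\to La'$ factors through $Lz$ and
is null. This is the obstruction to lifting $\hat fs$.
\end{proof}

\begin{theorem}\label{thm-algebraization}
Let $\cc$ be a smooth and proper category over a connective $E_\infty$-ring
$R$. Then extension of scalars gives an equivalence
\[
\cc^c\xrightarrow{\ \sim\ }\lim_n(\cc_{R_n})^c.
\]
\end{theorem}

\begin{proof}
The identity morphism of a compact object of $\cc$ is small. By
Lemma~\ref{lem-proper}, the module $\Hom(G,G')$ is perfect, and hence
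complete, for all $G,G'\in\cc^c$. Since
\[
\Hom(G,G')\otimes R_n\simeq\Hom_{R_n}(G\otimes R_n,G'\otimes R_n),
\]
the functor is fully faithful.

Let compact objects $G_n\in\cc_{R_n}$ and equivalences
$G_{n+1}\otimes_{R_{n+1}}R_n\simeq G_n$ be given. They define two towers, on
$\cp^\op$ and on $\cp$ respectively:
\[
M_n(a)=\Hom(a,G_n),\qquad N_n(a)=\Hom_{R_n}(G_n,a\otimes R_n).
\]
Apply Lemma~\ref{lem-proper} to the proper $R_n$-category
$\cc_{R_n}\subset\cd_{R_n}$ and to its small morphisms $\id_{G_n}$ and
$f\otimes R_n$. It shows that $M_n$ and $N_n$ are almost bounded below. Thus
Proposition~\ref{prop-limit} applies to both towers. Put
\[
M=\lim_nG_n\in\cd,\qquad G=\Gamma M\in\cc,\qquad N=\lim_nN_n\in\cd^\vee.
\]
The fiber of $M\otimes R_n\to G_n$ is negligible, so it is annihilated by
$\Gamma$. Therefore the compatible morphisms $G\to G_n$ induce equivalences
\begin{equation}\label{eq-reduction}
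G\otimes R_n\simeq G_n.
\end{equation}
The object $G$ is almost bounded below, being the fiber of $M\to\Lambda M$.
We have to prove that it is compact.

By Lemma~\ref{lem-pairing}, the module $N(G)$ is bounded below, and hence
complete. The fiber of $N\otimes R_n\to N_n$ is negligible, so it vanishes on
$G$. Since $G_n$ is compact, we obtain
\[
N(G)\simeq\lim_nN(G)\otimes R_n\simeq\lim_nN_n(G)
\simeq\lim_n\Hom_{R_n}(G_n,G\otimes R_n).
\]
The inverses of the equivalences \eqref{eq-reduction} form a compatible family
of homotopy classes. By the Milnor sequence, this family comes from an element
$\sigma\in\pi_0N(G)$.

The functor $N$ is extended from $\cp$ by filtered colimits. So there are an
object $a\in\cp$, a morphism $p:a\to G$, and an element $s\in\pi_0N(a)$ with
$N(p)(s)=\sigma$. By \eqref{eq-reduction},
\[
N(a)=\lim_n\Hom_{R_n}(G_n,a\otimes R_n)\simeq\Hom(G,\hat a),
\]
naturally in $a$. We thus regard $s$ as a morphism $G\to\hat a$. Write
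$p=p'f$ with $f:a\to a'$ small. By Lemma~\ref{lem-completion}, the morphism
$\hat fs$ lifts to a morphism $s':G\to a'$. Consider the endomorphism
\[
e=\bigl[G\xrightarrow{\ s'\ }a'\xrightarrow{\ p'\ }G\bigr].
\]
Under \eqref{eq-reduction}, the morphism $e\otimes R_0$ corresponds to the
image of $\sigma$ in $\pi_0N_0(G)$. It is therefore an equivalence.

Let $Z\in\cc$ be the cofiber of $e$. It is almost bounded below, and
$Z(b)\otimes R_0=0$ for each $b\in\cp$. For small $g$, the morphism $Z(g)$
factors through a bounded below module, so it is null by \eqref{eq-nakayama}.
By Lemma~\ref{lem-small}(c), $Z=\Gamma Z=0$. Hence $e$ is an equivalence, and
$G$ is a retract of the compact object $a'$.
\end{proof}

\begin{proposition}\label{prop-trivial}
Let $\cc$ be an invertible $R$-category. If $\cc_{R_0}$ is trivial, then so is
$\cc$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm-known}(c), each $\cc_{R_n}$ is compactly generated. By
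Theorem~\ref{thm-known}(a), it is trivial. Choose $G_n\in\cc_{R_n}$ such that
the functor $W\mapsto W\otimes_{R_n}G_n$ is an equivalence
$\Mod_{R_n}\to\cc_{R_n}$. The objects $G_n$ and
$G_{n+1}\otimes_{R_{n+1}}R_n$ differ by an invertible $R_n$-module, and this
module lifts to an invertible $R_{n+1}$-module. Twisting $G_1,G_2,\dots$ in
turn, we may assume that $G_{n+1}\otimes_{R_{n+1}}R_n\simeq G_n$ for all $n$.

By Theorem~\ref{thm-algebraization}, there is a compact object $G\in\cc$ with
$G\otimes R_0\simeq G_0$. The functor $W\mapsto W\otimes G$ has the continuous
right adjoint $G^\vee=\Hom(G,-)$. The unit and the counit of this adjunction
are given by morphisms
\[
R\to\Hom(G,G),\qquad G^\vee\boxtimes G\to\Id_\cc.
\]
The first is a morphism of perfect $R$-modules. So is the second, since it is
a morphism between compact objects of $\End\cc\simeq\Mod_R$. Both become
equivalences after tensoring with $R_0$, hence both are equivalences.
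\end{proof}

\begin{theorem}\label{thm-main}
Every invertible presentable stable category over a connective $E_\infty$-ring
$R$ is compactly generated. It is therefore the category of modules over an
Azumaya $R$-algebra, and the group of all invertible $R$-categories is
\[
H^1_\et(\Spec\pi_0R,\ZZ)\times H^2_\et(\Spec\pi_0R,\GG_m).
\]
\end{theorem}

\begin{proof}
Let $\cc$ be invertible. By Theorem~\ref{thm-known}(c,a), the category
$\cc_{R_0}$ becomes trivial over a faithfully flat \'etale $R_0$-algebra. By
\cite[Theorem~7.5.0.6]{HA}, this algebra is $\pi_0R'$ for a faithfully flat
\'etale $R$-algebra $R'$. Proposition~\ref{prop-trivial}, applied over $R'$,
shows that $\cc_{R'}$ is trivial. Hence $\cc$ is compactly generated by
Theorem~\ref{thm-known}(b). The remaining assertions follow from
Theorem~\ref{thm-known}(a).
\end{proof}

\begin{corollary}
If $R$ is connective and $\pi_0R=\ZZ$, then every invertible $R$-category is
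trivial. This applies to the sphere $\Sph$, to $ko$, $ku$, $MU$, and to
$\mathit{tmf}$. In particular, every invertible presentable stable
$\infty$-category is equivalent to the category of spectra.
\end{corollary}

\begin{proof}
The groups $H^1_\et(\Spec\ZZ,\ZZ)$ and $H^2_\et(\Spec\ZZ,\GG_m)$ vanish.
\end{proof}

\begin{corollary}
Every invertible H-unital $A_\infty$-category over a connective
$E_\infty$-ring is Morita equivalent to a unital Azumaya algebra.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm-main} to its derived category, and use the description
of the derived category of a unital algebra from the proof of
Proposition~\ref{prop-units}.
\end{proof}

\end{document}
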